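\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\GG{\mathbb{G}}
\newcommand\OO{\mathcal{O}}
\newcommand\HH{\mathcal{H}}
\newcommand\MM{\mathcal{M}}
\newcommand\XX{\mathcal{X}}
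\newcommand\Qbar{\overline{\QQ}}

\title[Integral points and large local systems]{Integral points on varieties with a large local system:\\ specialization and persistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a specialization theorem of N\'eron type for varieties carrying a large complex local system. It implies that, on such a variety, finiteness (resp.~non-density) of integral points over number fields persists over all finitely generated domains of characteristic zero. Javanpeykar and Litt proved this for integral variations of Hodge structure. Here the local system is arbitrary, and the variety need not be of log general type. For finiteness, the base ring need not be finitely generated either. As an application, we prove the Zariski dense orbit conjecture for endomorphisms of varieties with a big local system.
\end{abstract}

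\maketitle

\section{Introduction}

Javanpeykar and Litt \cite[Theorem~1.1]{JL} showed that, on a variety with a quasi-finite period map, finiteness and non-density of integral points pass from number fields to finitely generated fields. In this paper we replace their Hodge-theoretic hypothesis by a topological one.

\begin{definition}
A complex local system on a complex variety $X$ is \emph{large} if its pull-back along every non-constant morphism from a smooth connected curve has infinite monodromy. If $X$ is integral, the local system is \emph{big} if this holds for the curves not contained in some fixed countable union of proper closed subsets. A variety over $k$ \emph{carries} such a local system if it descends to a subfield $k_0\subset k$ and its base change along some embedding $k_0\to\CC$ does.
\end{definition}

\begin{theorem}[Main Result, I]\label{thm:main}
Let $R$ be a finitely generated domain of characteristic zero, let $k=\overline{\Frac R}$, and let $\XX$ be a separated $R$-scheme of finite type such that $X=\XX_k$ carries a large local system. The following are equivalent.
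\begin{enumerate}
\item For each finitely generated $R$-subalgebra $R'\subset k$, the set $\XX(R')$ is finite (resp.~not dense in $X$).
\item For each domain $R''\supset R$ which is finitely generated over $R$, the set $\XX(R'')$ is finite (resp.~not dense in $\XX_{\overline{\Frac R''}}$).
\end{enumerate}
For non-density, it is enough that the normalization of each irreducible component of $X$ carries a big local system.
\end{theorem}

A polarized integral variation of Hodge structure with quasi-finite period map is a large local system, so the case $R\subset\Qbar$ contains the theorem of Javanpeykar--Litt. We do not ask for the local system to be integral, to underlie a variation of Hodge structure, or to be semisimple.

Theorem~\ref{thm:main} comes from a geometric statement, which extends N\'eron's specialization theorem beyond algebraic groups. We say that an integral variety $X$ \emph{satisfies} (F) if it has a desingularization $\widetilde X$ with the following property: every morphism from a connected finite \'etale cover of $\widetilde X$ to a moduli scheme $\mathcal A_g^{[3]}$ of principally polarized abelian varieties with level $3$ structure is constant. By a theorem of Faltings, (F) holds whenever the points over some finitely generated domain are dense (Lemma~\ref{lem:F}).

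\begin{theorem}[Main Result, II]\label{thm:spec}
Let $X$ and $V$ be varieties over $k$, with $V$ integral. Let $\Sigma$ be any set of morphisms $V\to X$, and write $\Sigma(t)=\{f(t):f\in\Sigma\}$.
\begin{enumerate}
\item Suppose that $X$ carries a large local system. If $\Sigma$ is infinite, then $\Sigma(t)$ is infinite for some $t\in V(k)$.
\item Suppose that $X$ is integral and that its normalization carries a big local system. Suppose also that this local system is semisimple or that $X$ satisfies {\rm(F)}. If the union of the graphs of the elements of $\Sigma$ is dense in $V\times X$, then $\Sigma(t)$ is dense in $X$ for some $t\in V(k)$.
\end{enumerate}
\end{theorem}

The point is that $k$ may be countable, so that one cannot take $t$ very general. Since the elements of $\Sigma$ need not have a common finitely generated field of definition, we can also allow base rings such as the $S$-integers of an infinite algebraic extension of $\QQ$.

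\begin{theorem}[Main Result, III]\label{thm:rings}
The finiteness statement of Theorem~\ref{thm:main} holds for every domain $R$ of characteristic zero. So does the non-density statement, if each irreducible component of $X$ satisfies the hypotheses on $X$ in Theorem~\ref{thm:spec}(2).
\end{theorem}

Taking for $\Sigma$ the iterates of an endomorphism gives a case of the Zariski dense orbit conjecture \cite{AC,MS}. For abelian and semi-abelian varieties, this case is due to Ghioca--Scanlon \cite{GSc} and Ghioca--Satriano \cite{GSa}.

\begin{theorem}[Main Result, IV]\label{thm:orbit}
Let $X$ be an integral variety over $k$ whose normalization carries a big local system. Let $\varphi:X\to X$ be a dominant morphism which fixes no non-constant rational function. Then some point of $X(k)$ has a dense orbit under $\varphi$.
\end{theorem}

\subsection{Finiteness results}
The Persistence Conjecture \cite{Jav,vBJK} predicts the finiteness statement of Theorem~\ref{thm:main} for all varieties. Besides the case of period maps, it was proved by van Bommel--Javanpeykar--Kamenova \cite{vBJK} for varieties with a quasi-finite morphism to a semi-abelian variety. Such varieties also carry large local systems. Other cases are treated in \cite{Jav,vBJK,Lic}.

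A proof of Vojta's conjecture, and of the strong Bombieri--Lang conjecture over finitely generated fields, was announced in December 2026 \cite{OAI}; see the account in \cite[\S2]{Des}. We make no use of it. The Lang--Vojta conjecture gives both conditions of Theorem~\ref{thm:main} when all subvarieties of $X$ are of log general type, as they are in \cite{JL}. It does not apply to base rings which are not finitely generated, and it does not produce points over number fields on the varieties which are expected to have many of them.

For an example of the latter kind, take the complement of the zero section in an ample line bundle on a non-zero abelian variety, and remove any closed subset of codimension at least two. The resulting variety has log Kodaira dimension zero and carries a large unipotent local system. It has no generically finite morphism to a semi-abelian variety, and no non-constant period map.

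To prove Theorem~\ref{thm:spec}(1), we show that maps from a curve have bounded degree in the directions seen by the semisimple part of the monodromy (Sections~\ref{sec:bounded} and~\ref{sec:ss}). This step adapts methods of Buium, Noguchi--Winkelmann--Yamanoi, Zuo and Yamanoi, and rests on the non-abelian Hodge theory of \cite{BBT2,CDY}. In the remaining directions the monodromy is solvable, and N\'eron's theorem applies.

\subsection{Non-density results}
The proof in \cite{JL} uses that the maps from a fixed curve form a bounded family. This already fails for an elliptic curve. We reduce instead to torus bundles over abelian varieties, which we treat in Section~\ref{sec:torus}. There we evaluate a sequence of maps at $m$ points which are $p$-adically close to each other. The logarithms of the values depend on a number of parameters which does not grow with $m$, and an Ax--Schanuel inequality then forces one of the evaluations to be dense. The combination of $p$-adic interpolation with functional transcendence goes back to Skolem and Chabauty, and is central to \cite{LV}.

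\begin{remark}[What is not proved]
We do not prove the Persistence Conjecture for all varieties. Theorem~\ref{thm:spec} is false without a hypothesis on $X$: if $f_n$ is the product of the first $n$ irreducible elements of $\ZZ[t]$ in some enumeration, then $\{f_n(t)\}_{n\ge1}$ is finite for every $t\in\Qbar$. We also do not know whether (F) can be dropped from Theorem~\ref{thm:spec}(2). This affects Theorem~\ref{thm:rings}, but not Theorems~\ref{thm:main} and~\ref{thm:orbit}.
\end{remark}

\begin{con}
The field $k$ is algebraically closed of characteristic zero. Varieties are separated schemes of finite type over a field; in Sections~\ref{sec:bounded}--\ref{sec:torus} the field is $\CC$ unless we say otherwise. Density refers to the Zariski topology. A desingularization is a proper birational morphism from a smooth quasi-projective variety. ``Generically finite'' means generically finite onto the image.
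\end{con}

\section{Bounded sequences of curves}\label{sec:bounded}

Fix a non-principal ultrafilter on $\mathbb N$. A statement holds for \emph{almost all} $i$ if it holds on a set belonging to the ultrafilter, and we freely discard the other indices. Let $\KK$ be the corresponding ultrapower of $\CC$.

The \emph{locus} of a sequence of morphisms from integral varieties to a variety $Y$ is the smallest closed subset containing almost all of their images. It is irreducible. The sequence is \emph{generic} if its locus is $Y$. A sequence of points of $Y$ defines a point of $Y(\KK)$, whose transcendence degree over $\CC$ is the dimension of the locus.

A generic sequence of maps from smooth curves lifts along any proper birational morphism. A sequence of maps from a fixed smooth curve $C$ lifts along any finite \'etale cover, after replacing $C$ by one finite \'etale cover. Indeed, $C$ has only finitely many such covers of given degree.

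Let $D_i$ be smooth connected curves of bounded genus with a bounded number of punctures, and let $\overline D_i$ be their smooth completions. Let $\MM$ be the ultraproduct of the fields $\CC(D_i)$, and let $F\subset\MM$ consist of the sequences of functions of bounded degree. Choose $z\in F\setminus\KK$. Then $F$ is the algebraic closure of $\KK(z)$ in $\MM$, and it is finite over $\KK(z)$. The derivation $\delta=d/dz$ of $\MM$ preserves $F$ and has field of constants $\KK$. Any finite extension of $F$ is obtained by replacing the $D_i$ by covers of bounded degree and genus. A sequence $f_i:D_i\to Y$ defines a point of $Y(\MM)$. We call the sequence \emph{bounded} if this point lies in $Y(F)$; for $Y\subset\mathbb P^N$, this says that the $f_i$ have bounded degree.

The next proposition is a case of the geometric Lang--Vojta conjecture. For covers of abelian varieties, compare \cite{Yam2,XY,Gao}, and for covers of $\GG_m^2$, compare \cite{CZ}. We prove the form that we need, using ideas from \cite{Bui,NWY,Yam2}.

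\begin{proposition}\label{prop:alb}
Let $Y$ be a smooth connected quasi-projective variety of log general type. Let $(a,q):Y\to A\times Q$ be a generically finite morphism, where $A$ is a semi-abelian variety. If $f_i:D_i\to Y$ is generic and $q\circ f_i$ is bounded, then $f_i$ is bounded.
\end{proposition}

\begin{proof}
Let $y\in Y(\MM)$ be the point defined by the $f_i$. Choose a semi-abelian subvariety $B\subset A$ of least dimension such that the image of $a(y)$ in $A/B$ is $F$-rational. If $B=0$, then $y$ is algebraic over $F$, and we are done. Assume $B\neq0$. After a finite extension of $F$, write $a(y)=a_0+b$ with $a_0\in A(F)$ and $b\in B(\MM)$.

Invariant forms on $A$ pull back to logarithmic forms on the $D_i$. Hence the logarithmic derivative $\beta$ of $b$ with respect to $\delta$ lies in $\Lie B\otimes F$. For any equivariant compactification $\overline B$ of $B$, the derivation $\partial=\delta+\beta$ acts on the structure sheaf of $\overline B_F$, and
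\[
\delta(\phi(b))=(\partial\phi)(b)
\]
for every local function $\phi$.

\emph{Step 1: a closed subscheme $W\subset\overline B_F$ with $\partial$-stable ideal is $B$-stable.} The ideal of the translate $W_\MM-b$ is $\delta$-stable, so it is generated by constants. Thus $W_\MM=W_{0,\MM}+b$ with $W_0$ defined over $\KK$. The transporter of $W_0$ to $W$ is a coset of the stabilizer $B_1$ of $W_0$; it is defined over $F$ and contains $b$. Therefore the image of $b$ in $B/B_1^\circ$ is $F$-rational. Connected subgroups of $B$ are defined over $\CC$, so minimality gives $B_1=B$. In particular, $b$ is a generic point of $B_F$.

\emph{Step 2: a cover of $B$.} Let $V$ be the component containing $y$ of the fibre of $Y_F\to(A/B\times Q)_F$ through $y$. This fibre is a base change of the generic fibre of $Y$ over its image. So $V$ is smooth, and it is of log general type by easy addition. It is geometrically integral since $\MM/F$ is regular. The morphism $\pi=a-a_0:V\to B_F$ is generically finite and sends $y$ to $b$. By Step 1, it is dominant and $y$ is generic in $V$.

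Choose a divisor $E\subset B_F$ outside which $\pi$ is finite \'etale. Take $\overline B$ to be the bundle of smooth projective toric varieties over the abelian quotient of $B$ given by a fan which refines the normal fan of the Newton polytope of $E$ on the generic fibre. Then the closure $\overline E$ contains no closed $B$-orbit, hence no orbit.

Fix an ample line bundle $L$ on $\overline B$ and a finite affine cover $(U_\alpha)$ trivializing it. Represent $b$ by maps $b_i:\overline D_i\to\overline B$, and put $d_i=\deg b_i^*L$. Then $d_i\to\infty$ along the ultrafilter. Call a subset of $\overline D_i$ \emph{negligible} if its size is bounded independently of $i$. The zeros and poles of a non-zero element of $F$ form a negligible set and have bounded order; the same holds for $\delta$. In particular, finitely many identities with coefficients in $F$ can be evaluated at all points outside a negligible set. We say that $b_i$ \emph{meets} a closed subset $Z\subset\overline B_F$ at $v\in b_i^{-1}(U_\alpha)$ if $\phi(b)$ vanishes at $v$ for all $\phi$ in a fixed finite set of generators of $I_Z$ on $U_{\alpha,F}$. We use the same language for $f_i$ and closed subsets of $V\subset Y_F$.

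\emph{Step 3: the multiplicities along $\overline E$ are bounded.} By Step 1, the ideal $\sum_j\partial^jI_{\overline E}$ is the unit ideal. So on $U_{\alpha,F}$, the function $1$ is a finite combination of functions $\partial^j\phi$, where $\phi$ runs over generators of $I_{\overline E}$. The derivation $\delta$ lowers orders of vanishing by a bounded amount. It follows that, at every $v\in b_i^{-1}(U_\alpha)$, one of these generators satisfies $\ord_v\phi(b)\le O(1)$.

\emph{Step 4: if $Z\subset\overline B_F$ has codimension at least two, then $b_i$ meets $Z$ at $o(d_i)$ points.} Let $I_N$ be the ideal of those $\phi$ for which $\phi,\partial\phi,\dots,\partial^{N-1}\phi\in I_Z$. The map $\phi\mapsto\partial^N\phi$ embeds $I_N/I_{N+1}$ linearly in $\OO_Z$. Hence
\[
h^0(I_N\otimes L^\ell)\ge h^0(L^\ell)-N\,h^0(Z,L^\ell).
\]
For a small fixed $c>0$ and all large $\ell$, we obtain a non-zero section $\sigma$ of $I_N\otimes L^\ell$ with $N\ge c\ell^2$. The value $\sigma(b)$ is non-zero and has at most $\ell d_i+O_\ell(1)$ zeros. Outside a negligible set, it vanishes to order at least $N$ wherever $b_i$ meets $Z$. So there are at most $d_i/(c\ell)+O_\ell(1)$ such points, for every large $\ell$.

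\emph{Step 5: conclusion.} Let $\mathrm{vol}$ be an invariant volume form on $B$, and let $u\cdot\pi^*\mathrm{vol}^{\otimes m}$ be a non-zero logarithmic pluricanonical form on $V$, with $u\in F(V)$. We claim that $u(y)$ has degree $o(d_i)$.

Consider $u$ on the normalization of $\overline B_F$ in $F(V)$. It has no polar divisor over $B_F\setminus E$. It has none over a boundary divisor either, because $\pi^*\mathrm{vol}$ has a simple pole there. So there is an $M$ such that $\phi^Mu$ is integral over $\OO(U_{\alpha,F})$ for each generator $\phi$ of $I_{\overline E}$. By Step 3, the poles of $u(y)$ have bounded order.

Outside a negligible set, a pole $v$ of $u(y)$ is a point where $f_i$ meets a component $P$ of the zero divisor of $\pi^*\mathrm{vol}$ in $V$. If $\pi(P)$ has codimension at least two, then Step 4 allows only $o(d_i)$ such points. Otherwise $\pi$ ramifies along $P$ over a prime divisor $E_1\subset B_F$, so that $\pi^*I_{E_1}\subset I_P^2$. Then $\ord_v\phi(b)\ge2$ for the generators $\phi$ of $I_{E_1}$, and $b_i$ meets the zero set of $I_{E_1}+\partial I_{E_1}$ at $v$. By Step 1 this set has codimension at least two, and Step 4 applies again. This proves the claim.

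Since $V$ is of log general type, $F(V)$ is algebraic over the field generated by $F$ and finitely many such functions $u$. So the coordinates of $b$ have degree $o(d_i)$. This gives $d_i=o(d_i)$, a contradiction.
\end{proof}

\section{Semisimple monodromy}\label{sec:ss}

We use the following results. In the first four, $S$ is a smooth connected quasi-projective variety.

\begin{enumerate}
\item[(A)] If $\pi_1(S)$ has a big, Zariski dense representation in a semisimple group, then $S$ is of log general type \cite[Theorem~A]{CDY}.

\item[(B)] Let $(\overline S,\Delta)$ be a simple normal crossings compactification, and let $\tau$ be a semisimple representation of $\pi_1(S)$ over a $p$-adic field. There are a finite Galois cover $\pi$ of $\overline S$ and a finite Galois-stable set of sections of $\pi^*\Omega^1_{\overline S}(\log\Delta)$, such that $\tau$ is bounded on every smooth connected variety over $\pi^{-1}(S)$ on which these one-forms vanish. This is the spectral cover; see \cite[Theorem~E and its proof]{CDY}.

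\item[(C)] Every representation $\pi_1(S)\to\mathrm{GL}_n(\CC)$ can be deformed to one which underlies a polarized complex variation of Hodge structure \cite[Theorem~10.5]{Moc}. A semisimple local system whose traces are algebraic integers, and all of whose Galois conjugates underlie such variations, is a direct factor of a polarized integral variation \cite[proof of Theorem~5]{Sim}.

\item[(D)] After a finite \'etale cover, the period map of a polarized integral variation on $S$ is a dominant morphism $\Phi:S\to P$ to a quasi-projective variety, followed by a closed immersion \cite[Theorem~1.1]{BBT1}. The morphisms from a fixed smooth curve to $P$ have bounded degree \cite[Theorem~4.2]{JL}.

\item[(E)] Let $\rho$ be a local system on a connected normal variety $Y$. After replacing $Y$ by a connected finite \'etale cover, there is a dominant morphism $s:Y\to S$, with connected general fibres and with $S$ normal and quasi-projective, having the following properties. The monodromy of $\rho$ on connected subvarieties of fibres of $s$ is solvable, and $\pi_1(S)$ has a large, Zariski dense representation in a (possibly trivial) connected semisimple adjoint group $H$.
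\end{enumerate}

To obtain (E), pass to a cover on which the algebraic monodromy group $G$ is connected. Let $H$ be the adjoint group of the quotient of $G$ by its radical, and pass to a further cover on which the monodromy in $H$ is torsion-free. Then $s$ is the Shafarevich morphism of the resulting local system $\Lie H$, given by \cite[Theorem~1.3]{BBT2}.

The dichotomy in the next proof follows \cite{Zuo,Yam1,CDY}.

\begin{theorem}\label{thm:bounded}
Let $S$ be a connected normal quasi-projective variety with a big, Zariski dense representation $\sigma:\pi_1(S)\to H(\CC)$, where $H$ is a connected semisimple adjoint group. For a smooth connected curve $C$, every generic sequence $f_i:C\to S$ is bounded.
\end{theorem}

\begin{proof}
We may assume that $S$ is smooth and of positive dimension. Let $\sigma_j$ be the component of $\sigma$ in a simple factor $H_j$ of $H$, and let $V_j$ be its adjoint representation, of rank $n$. Call a subgroup $N\subset\pi_1(S)$ \emph{$j$-essential} if $\sigma_j(N)$ is infinite and the normalizer of $N$ has finite index. For such $N$, the group $\sigma_j(N)$ is Zariski dense in $H_j$.

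\emph{Step 1: for each $j$, either some semisimple $p$-adic representation $\tau_j$ is unbounded on all $j$-essential subgroups, or $\End V_j$ is a direct factor of a polarized integral variation.} Let $Z\subset\Hom(\pi_1(S),\mathrm{GL}_n(\CC))$ be the closed set of those $V$ for which $\End V$ and $\End V_j$ have the same character. Every $V\in Z$ is irreducible on every $j$-essential $N$, since the trivial representation occurs only once in $\End V_j|_N$.

Let $\tau$ be the generic point of a $\Qbar$-irreducible component of $\Hom(\pi_1(S),\mathrm{GL}_n)$ which meets $Z$. Then $\tau$ is defined over a finitely generated field, and is absolutely irreducible on every $j$-essential $N$. Suppose that some trace of $\End\tau$ is not an algebraic integer. Embed the field in a $p$-adic field so that this trace is not integral. If $\tau(N)$ were bounded, it would span a lattice in $\End\tau$ stable under the normalizer of $N$. Then $\End\tau$ would be bounded, which it is not. So we can take $\tau_j=\tau$.

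Otherwise, the traces of $\End$ are constant algebraic integers on every component meeting $Z$. Then $Z$ and its Galois conjugates are unions of connected components of the representation variety, and (C) gives the second alternative.

\emph{Step 2: a generically finite map.} After a finite \'etale cover, let $\Phi:S\to P$ be the map given by (D) for the sum of the integral variations from Step 1. Take a Galois cover of $\overline S$, with group $W$, which dominates the spectral covers of the $\tau_j$, and let $\eta_1,\dots,\eta_r$ be the forms from (B). Let $Y$ be an equivariant desingularization of the part of this cover over $S$. Let $A$ be the quotient of the semi-abelian Albanese variety of $Y$ by the largest connected subgroup on which all $\eta_\nu$ vanish, and let $a:Y\to A$ be the induced map. A map from a connected curve to $A$ is constant if and only if all $\eta_\nu$ pull back to zero.

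The map $(a,\Phi)$ is generically finite. Indeed, if a component of a very general fibre had positive dimension, then the image of its fundamental group would be $j$-essential for some $j$, since $\sigma$ is big. But each $\tau_j$ is bounded on this group by (B), and each of the integral variations has finite monodromy on it.

\emph{Step 3: curves of bounded genus.} Lift $f_i$ to a map $h_i:E_i\to Y$ which is equivariant for the Galois group $W_i\subset W$ of a connected Galois cover $E_i\to C$. Let $I\subset W_i$ be the subgroup fixing all the forms $h_i^*\eta_\nu$; we may assume it is independent of $i$. Put $D_i=E_i/I$, and let $\omega_C$ be the log canonical bundle of the completion of $C$. The $h_i^*\eta_\nu$ are sections of the pull-back of $\omega_C$. The product of their non-zero differences, over ordered pairs, descends to a non-zero section of $\omega_C^e$ with $e\le r^2$. The cover $D_i\to C$ can only branch at zeros of this section. So the $D_i$ have bounded genus and a bounded number of punctures.

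Put $a_1=\sum_{w\in I}a\circ w$ and $a_2=|I|\,a-a_1$. All $\eta_\nu$ pull back to zero along $a_2\circ h_i$, so this map is constant. The map $a_1$ descends to $Y/I$, as does the map
\[
q=\bigl(\{a_2\circ w\}_{w\in I},\Phi\bigr):Y\longrightarrow\mathrm{Sym}^{|I|}A\times P.
\]
The pair $(a_1,q)$ is generically finite, and $q$ is bounded along the induced maps $D_i\to Y/I$ by (D). A desingularization of $Y/I$ is of log general type by (A). Proposition~\ref{prop:alb} now gives the result.
\end{proof}

\section{Torus bundles over abelian varieties}\label{sec:torus}

A \emph{torus bundle} is a torsor $\HH\to A$ under a torus $T$ over an abelian variety $A$. We write $\Lambda$ for the character lattice of $T$ and $L_\chi$ for the line bundle on $A$ attached to $\chi\in\Lambda$. A map $g$ to $\HH$ gives a nowhere vanishing section $g^\chi$ of the pull-back of $L_\chi$. The first lemma explains why these bundles occur.

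\begin{lemma}\label{lem:unipotent}
Every smooth connected quasi-projective variety $X$ has a morphism $h$ to a torus bundle such that all unipotent local systems on $X$ are trivial on the smooth curves contracted by $h$.
\end{lemma}

\begin{proof}
Let $\overline X$ be a simple normal crossings compactification with boundary components $\Delta_a$, and let $\alpha:\overline X\to A$ be its Albanese map. Let $\Lambda$ be the group of divisors $E$ supported on the boundary with $\OO(E)\in\alpha^*\Pic A$. A basis of $\Lambda$ gives line bundles on $A$ with trivializations over $X$, hence a map $h:X\to\HH$.

Let $\gamma:D\to X$ be a smooth connected curve contracted by $h$. The Malcev Lie algebras of $\pi_1(D)$ and $\pi_1(X)$ have functorial mixed Hodge structures \cite{Mor,Hai}. By strictness, it suffices to show that $\gamma$ induces zero on their weight-graded Lie algebras. The one for $D$ is generated by $H_1(\overline D)$, in weight $-1$, and by the loops around the punctures, in weight $-2$. For $X$ we have $\mathrm{Gr}_{-1}=H_1(A,\QQ)$, so $H_1(\overline D)$ maps to zero.

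Let $m_a$ be the multiplicity of $\gamma^*\Delta_a$ at a puncture. The loop around this puncture maps to $\sum m_a\epsilon_a\in\mathrm{Gr}_{-2}$, where $\epsilon_a$ is the class of a meridian of $\Delta_a$. Since $h\circ\gamma$ is constant, the linear form $\Delta_a\mapsto m_a$ vanishes on $\Lambda$. A boundary divisor whose class lies in $\alpha^*H^2(A,\QQ)$ is the pull-back in cohomology of a Hodge class, by semisimplicity. As $\Pic^0\overline X=\alpha^*\Pic^0A$, it has a multiple in $\Lambda$. By duality, there is $\zeta\in H_2(\overline X,\QQ)$ with $\alpha_*\zeta=0$ and $\zeta\cdot\Delta_a=m_a$ for all $a$.

Represent a multiple of $\zeta$ by a closed connected oriented surface transverse to the boundary. Removing small discs around the intersection points gives a relation in $\pi_1(X)$. It expresses the same multiple of $\sum m_a\epsilon_a$ as $\sum[x_l,y_l]$, where $\sum x_l\wedge y_l\in\bigwedge^2H_1(A,\QQ)$ is a multiple of $\alpha_*\zeta=0$. So $\sum m_a\epsilon_a=0$.
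\end{proof}

Let $A^\natural\to A$ be the universal vector extension. It has dimension $2\dim A$, its global functions are constant, and no proper subgroup of it surjects onto $A$ \cite{Bri}. In particular, all its global differential forms are invariant. Since $H^1(A,\OO)$ dies on $A^\natural$, every line bundle on $A$ acquires a connection there.

Put $\HH^\natural=\HH\times_AA^\natural$. Let $\omega$ be the canonical $\Lie A^\natural$-valued form on $A^\natural$, and let $\theta$ be a $\Lie T$-valued connection form on $\HH^\natural$. Then
\[
d\omega=0,\qquad d\theta=\tfrac12\kappa(\omega,\omega)
\]
for an alternating bilinear map $\kappa$ on $\Lie A^\natural$ with values in $\Lie T$. A formal germ $h\in\HH^\natural(\CC[[Y_1,\dots,Y_e]])$ has \emph{logarithms}: these are vectors of power series $x$ and $\lambda$ with
\[
h^*\omega=dx,\qquad h^*\theta=d\lambda+\tfrac12\kappa(x,dx).
\]
The field $\CC(x,\lambda)$ does not depend on the choice of primitives. The following inequality is of the same kind as the Ax--Schanuel theorem for mixed period maps \cite{GK}. We prove it by Ax's method \cite{Ax}.

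\begin{lemma}\label{lem:ax}
Suppose that the image of $h$ in $A$ lies in no translate of a proper abelian subvariety. Let $\Lambda_h$ be the group of those $\chi$ for which $L_\chi$ is trivial and $h^\chi$ is constant in a trivialization. Then
\[
\trdeg_\CC\CC(h,x,\lambda)\ge2\dim A+\rk(\Lambda/\Lambda_h).
\]
\end{lemma}

\begin{proof}
Let $\mathbb E=\Frac\CC[[Y_1,\dots,Y_e]]$. In the module of K\"ahler differentials $\Omega_{\mathbb E/\CC}$, consider the components of
\[
\nu=h^*\omega-dx,\qquad\mu=h^*\theta-d\lambda-\tfrac12\kappa(x,dx)-\kappa(x,\nu).
\]
They vanish on each $\partial/\partial Y_l$, and we have $d\nu=0$ and $d\mu=\frac12\kappa(\nu,\nu)$. By Cartan's formula, they are killed by the Lie derivatives along the $\partial/\partial Y_l$. So the $\mathbb E$-linear relations among them are spanned by $\CC$-linear relations. It therefore suffices to show that the relations $\alpha\nu+\chi\mu=0$, with $\alpha\in(\Lie A^\natural)^\vee$ and $\chi\in\Lambda\otimes\CC$, form a space of dimension at most $\rk\Lambda_h$.

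We use that an invariant one-form on a commutative algebraic group which vanishes on an irreducible subvariety $Z$ also vanishes on the subgroup generated by $Z-Z$. Suppose first that $\chi=0$, and apply this to the Zariski closure of $(h,\alpha x)$ in $A^\natural\times\GG_a$. We get a subgroup which surjects onto $A$, hence onto $A^\natural$, and on which $\alpha\omega$ is the differential of the last coordinate. It is the graph of a homomorphism $A^\natural\to\GG_a$, which must be zero. So $\alpha=0$. Thus the components of $\nu$ are independent, and a relation is determined by $\chi$.

Differentiating a general relation gives $\chi\kappa(\nu,\nu)=0$, so $\chi\kappa=0$. Hence $\chi\in\Lambda_0\otimes\CC$, where $\Lambda_0$ consists of the characters with algebraically trivial line bundle. The quotient $G$ of $\HH$ with character lattice $\Lambda_0$ is a semi-abelian variety. The form $\alpha\omega+\chi\theta$ is an invariant form on $G\times_AA^\natural$, and it pulls back under $h$ to $d(\alpha x+\chi\lambda)$. Let $G'\subset G$ be the smallest connected subgroup with a coset containing the image of $h$. Applying the same principle in $(G\times_AA^\natural)\times\GG_a$ shows that $\chi$ vanishes on the Lie algebra of the maximal torus of $G'$. Since $G'$ surjects onto $A$, it follows that $\chi$ is in the complex span of the characters of the torus $G/G'$. These lie in $\Lambda_h$.
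\end{proof}

\begin{proposition}\label{prop:torus}
Let $k\subset\CC$ be algebraically closed, let $C$ be a smooth connected curve over $k$, and let $g_i:C_\CC\to\HH$ be morphisms to a torus bundle. Suppose that the locus of their graphs has dimension $n+1$. Then, for some $t\in C(k)$, the locus of the points $g_i(t)$ has dimension at least $n$.
\end{proposition}

\begin{proof}
We may assume that $C$ is affine. Fix $t_0\in C(k)$, and let $\iota:C\to J$ be the map to the Jacobian of its completion with $\iota(t_0)=0$. The projection of $g_i$ to $A$ is $c_i+u_i\iota$, with $c_i\in A$ and $u_i\in\Hom(J,A)$. Let $A'$ and $B$ be the smallest abelian subvarieties of $A$ such that, for almost all $i$,
\[
c_i\in c_0+A',\qquad u_i=u_0+v_i\quad\text{with }v_i\in\Hom(J,B),
\]
where $c_0$ and $u_0$ are fixed. We use the notation of Section~\ref{sec:bounded}, so that $F=\KK(C)$. Let $g\in\HH(\MM)$ and $g(t)\in\HH(\KK)$ be defined by the $g_i$ and the $g_i(t)$, and let $\bar g$ be the image of $g$ in $A$. Let $\Lambda_b$ be the group of those $\chi$ for which $g^\chi$ is algebraic over $F(\bar g)$. Then $g$ has transcendence degree at most
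\[
n_1=\dim B+\rk(\Lambda/\Lambda_b)
\]
over $F$.

\emph{Step 1: reduction to an estimate.} We will find, for every $m$, distinct points $t_1,\dots,t_m\in C(k)$ such that
\begin{equation}\label{eq:estimate}
\trdeg_\CC\CC(g(t_1),\dots,g(t_m))\ge mn_1-O(1).
\end{equation}
Here and below, $O(1)$ is independent of $m$.

To see that this suffices, choose a generic sequence of points $z_i$ of an integral variety $P$, defining $z\in P(\KK)$, such that $g$ has transcendence degree at most $n_1$ over $\CC(z)(C)$. The locus $\mathcal V\subset P\times C\times\HH$ of the curves $\{z_i\}\times\mathrm{graph}(g_i)$ has dimension at most $\dim P+1+n_1$, and it dominates the locus of the graphs. So, for all but finitely many $t$, each component of the fibre $\mathcal V_t$ has dimension at most $\dim P+n_1$ and has an $n$-dimensional image in $\HH$. For large $m$, \eqref{eq:estimate} provides such a $t=t_j$ for which $g(t)$ has transcendence degree at least $n_1$ over $\CC(z)$. Then $(z,g(t))$ is generic in a component of $\mathcal V_t$, and the proposition follows.

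\emph{Step 2: a $p$-adic disc.} Lift $\iota$ to $\iota^\natural:C\to J^\natural$ with $\iota^\natural(t_0)=0$, and lift $c_0$ to $c_0^\natural\in A^\natural$. Let $\Psi$ be the finitely generated group of morphisms $C\to A\times\GG_m$ which send $t_0$ to the identity. Let $w\in k(C)$ be a local parameter at $t_0$. Choose a finitely generated subring of $\CC$ over which all our fixed data, including $\Psi$ and $\Hom(J,A)$, are defined and have good reduction. It embeds in $\ZZ_p$ for some $p$ \cite[Chapter~5]{Cas}. We extend the embedding to an identification $\CC=\CC_p$, and write $O$ for the valuation ring.

Lift $c_i$ to an $O$-point $c_i^\natural$ of $c_0^\natural+A'^\natural$. The maps $g_i$ and $c_i^\natural+u_i^\natural\iota^\natural$ define a map $g_i^\natural:C\to\HH^\natural$. Translating each $g_i$ by a constant in $T$ changes the left side of \eqref{eq:estimate} by at most $\dim T$, and does not change $n_1$. So we may assume that $g_i^\natural(t_0)\in\HH^\natural(O)$.

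There is a disc $\mathbb D$ around $t_0$, independent of $i$, such that
\begin{equation}\label{eq:close}
g_i^\natural(t)\equiv g_i^\natural(t_0)\pmod p\qquad\text{for }t\in\mathbb D.
\end{equation}
For the component in $A^\natural$, this holds because every $u_i^\natural$ is integral. In an integral local trivialization of the bundle, the other coordinates are nowhere vanishing analytic functions on the disc, with unit value at $t_0$. Such functions are constant modulo $p$ once the radius is multiplied by $|p|$.

\emph{Step 3: the forms $(g_i^\natural)^*\omega$ and $(g_i^\natural)^*\theta$ lie in a fixed finite-dimensional space.} For $\omega$ this is clear. For $\theta$, fix $\chi$ and consider $M_i=(c_i+u_i)^*L_\chi\in\Pic J$, with its trivialization $g_i^\chi$ over $C$. The isomorphism classes of line bundles on $J$ trivialized over $C$ form a finitely generated group. Indeed, $\mathrm{NS}(J)$, the group of divisors supported on the punctures, and $\OO(C)^\times/\CC^\times$ are finitely generated. Choose connections over $J^\natural$ on generators of this group. The connection on $M_i$ induced by $\theta$ differs from the corresponding tensor product connection by an invariant form on $J^\natural$. This proves the assertion.

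\emph{Step 4: choice of the points.} We choose distinct $t_1,\dots,t_m\in C(k)\cap\mathbb D$ which are \emph{independent}: if $\psi_1,\dots,\psi_m\in\Psi$ and $\sum\psi_j(t_j)=0$, then all $\psi_j$ are zero.

Suppose that $t_1,\dots,t_{j-1}$ are rational over a finite extension $K$ of $\QQ_p$. The components of the power series $\log\psi$, for $\psi\in\Psi$, span a finite-dimensional subspace of $wK[[w]]$. Take a basis $\phi_1,\dots,\phi_l$ with distinct orders of vanishing. Let $t_j$ be the point near $t_0$ with $w(t_j)=p^{q+1/q}$, where $q$ is a large prime. It lies in $C(k)$. The valuations of $1,\phi_1(t_j),\dots,\phi_l(t_j)$ are distinct modulo the value group of $K$, so these numbers are linearly independent over $K$. Hence $\psi(t_j)$ is not $K$-rational for any non-zero $\psi\in\Psi$. Independence follows by induction.

Let $\mathbf A\subset A'\times B^m$ be the smallest abelian subvariety with a coset containing almost all of the points
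\[
\bigl(c_i-c_0,\ v_i\iota(t_1),\dots,v_i\iota(t_m)\bigr).
\]
It surjects onto $A'$. It also surjects onto $B^m$. Otherwise there are $\varphi_j\in\End B$, not all zero, with $\sum\varphi_j(v_i-v_{i'})\iota(t_j)=0$ for almost all $i$ and $i'$. Independence gives $\varphi_j(v_i-v_{i'})=0$, which contradicts the minimality of $B$. The kernel of $\mathbf A\to A'$ therefore has codimension at most $\dim A'$ in $B^m$. After deleting at most $\dim A'$ of the $t_j$, which is harmless for \eqref{eq:estimate}, we have $\mathbf A=A'\times B^m$.

\emph{Step 5: a formal germ.} Consider the tube of pairs $(h_0,h)$ of $O$-points of $\HH^\natural$ with the same reduction. Locally it is the product of an affinoid and an open unit polydisc. Write $\omega_0,\theta_0$ and $\omega,\theta$ for the forms from the two factors. There are unique analytic functions $\xi$ and $\zeta$ on the tube which vanish on the diagonal and satisfy
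\[
d\xi=\omega-\omega_0,\qquad d\zeta=\theta-\theta_0-\tfrac12\kappa(\xi,\omega+\omega_0),
\]
since the right-hand sides are closed and vanish on the diagonal.

By \eqref{eq:close}, almost all of the tuples $(g_i^\natural(t_0),\dots,g_i^\natural(t_m))$ lie in one affinoid, consisting of tuples $(h_0,\dots,h_m)$ with $h_j\equiv h_0\pmod p$. The analytic functions vanishing at almost all of them form a prime ideal. The quotient $\mathcal R$ by this ideal embeds in $\KK$ by evaluation. It also embeds in a ring $\CC[[Y_1,\dots,Y_e]]$, by completion at a regular closed point. We obtain formal germs $h_0,\dots,h_m$ satisfying the same algebraic relations as our sequence of tuples.

Put $\xi_j=\xi(h_0,h_j)$ and $\zeta_j=\zeta(h_0,h_j)$; their components lie in $\mathcal R$. Their values at the $i$-th tuple are iterated integrals of $(g_i^\natural)^*\omega$ and $(g_i^\natural)^*\theta$ from $t_0$ to $t_j$ in $\mathbb D$. By Step 3, these values are polynomials, with coefficients independent of $i$, in a fixed finite number of coordinates of the two forms. So all the $\xi_j$ and $\zeta_j$ together have transcendence degree $O(1)$. If $x_0,\lambda_0$ are logarithms of $h_0$, then
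\[
x_j=x_0+\xi_j,\qquad\lambda_j=\lambda_0+\zeta_j-\tfrac12\kappa(x_0,\xi_j)
\]
are logarithms of $h_j$. Thus the logarithms of $h_0,\dots,h_m$ have transcendence degree $O(1)$ as well.

Let $\mathbf H\to\mathbf A$ be the pull-back of the $T^m$-bundle $\HH^m$ along
\[
(c,b_1,\dots,b_m)\longmapsto\bigl(c_0+c+b_j+u_0\iota(t_j)\bigr)_{1\le j\le m}.
\]
By our choice of lifts, the $h_j$ define a germ $\mathbf h$ in $\mathbf H^\natural$. For the pulled-back connection, its logarithms lie in the field generated by those of the $h_j$. Lemma~\ref{lem:ax} applies to $\mathbf h$ by Step 4. The fibres of $\mathbf H^\natural\to\mathbf H$ have dimension $\dim\mathbf A$, so we get
\begin{equation}\label{eq:ax}
\trdeg_\CC\CC(g(t_1),\dots,g(t_m))\ge m\dim B+\rk(\Lambda^m/\Lambda_{\mathbf h})-O(1).
\end{equation}

\emph{Step 6: if $(\chi_1,\dots,\chi_m)\in\Lambda_{\mathbf h}$ and $\sum\chi_j=0$, then every $\chi_j$ lies in $\Lambda_b$.} This gives $\rk\Lambda_{\mathbf h}\le m\rk\Lambda_b+\dim T$, and so turns \eqref{eq:ax} into \eqref{eq:estimate}.

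Let $\mathcal L_j$ be the pull-back of $L_{\chi_j}$ to $A'\times B\times J$ along $(c,b,y)\mapsto c_0+c+b+u_0(y)$. By the theorem of the cube, $\mathcal L_j$ is determined by classes $N_j\in\Pic A'$, $K_j\in\Pic B$, $M_j\in\Pic J$ and homomorphisms
\[
\alpha_j:A'\to B^\vee,\qquad\beta_j:J\to B^\vee,\qquad\gamma_j:J\to A'^\vee.
\]
All six depend additively on $\chi_j$. The line bundle of $(\chi_1,\dots,\chi_m)$ on $\mathbf A$ is trivial, which means that
\[
\alpha_j=0,\qquad K_j+\beta_j\iota(t_j)=0,\qquad\sum_j\bigl(N_j+\gamma_j\iota(t_j)\bigr)=0.
\]
Since $\sum\chi_j=0$, we get $\sum\beta_j\iota(t_j)=0$ and $\sum\gamma_j\iota(t_j)=0$. Both $B^\vee$ and $A'^\vee$ map to $A$ with finite kernel, so independence gives $\beta_j=0$ and $\gamma_j=0$. Hence $K_j=0$, and $\mathcal L_j=N_j\boxtimes\OO_B\boxtimes M_j$.

Thus $g_i^{\chi_j}$ is a nowhere vanishing section of $\iota^*M_j$, tensored with the fibre of $N_j$ at $c_i-c_0$. Trivialize $\bigotimes_jN_j$. Then $\bigotimes_jg_i^{\chi_j}(t_j)$ is independent of $i$, by the definition of $\Lambda_{\mathbf h}$. So is $\bigotimes_jg_i^{\chi_j}(t_0)$, because $\sum\chi_j=0$. The ratios $e_j=g_i^{\chi_j}/g_{i'}^{\chi_j}$ are units on $C$, defined up to scalars, and we have just shown that $\prod_je_j(t_j)/e_j(t_0)=1$. By independence, each $e_j$ is constant. So $g^{\chi_j}$ is a $\KK$-multiple of a fixed section of $\iota^*M_j$. In particular it is algebraic over $F(\bar g)$, as required.
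\end{proof}

\section{Proof of Theorem \ref{thm:spec}}

It suffices to treat the case where $V$ is a curve, over all fields $k$. Indeed, the hypotheses on $X$ are stable under extension of $k$. If $\dim V\ge2$, fibre a dense open subset of $V$ in curves over a variety $V'$, and apply the case of curves to a component of the geometric generic fibre. The resulting point has a closure of dimension $\dim V-1$ in $V$. The restriction of $\Sigma$ to this closure is still infinite (resp.~still has dense graphs), and we conclude by induction.

So let $V=C$ be a smooth connected curve. We may replace $\Sigma$ by a countable subset, and then $k$ by a countable algebraically closed subfield. We can therefore assume that $k\subset\CC$, with the local system $\rho$ given on the base change to $\CC$. Recall that finite \'etale covers of the base change of a $k$-variety are defined over $k$.

\begin{proof}[Proof of (1)]
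Suppose that $f_i:C\to X$ are pairwise distinct and that $\{f_i(t)\}_i$ is finite for each $t\in C(k)$. Let $Y$ be the normalization of the locus of the graphs; it is defined over $k$. The fibres of $Y\to C$ have positive dimension and are finite over $X$. The $f_i$ give a generic sequence of sections $s_i$ such that
\begin{equation}\label{eq:wild}
\text{for each }t\in C(k),\text{ the point }s_i(t)\text{ is the same for almost all }i.
\end{equation}
These properties are preserved when we make an \'etale base change of $C$, or pass to a finite \'etale cover of $Y$ and lift the sections. In each case we keep the component which contains almost all sections.

We may thus assume that we have $s:Y_\CC\to S$ as in (E). By Theorem~\ref{thm:bounded}, the maps $s\circ s_i$ have degree at most some $d$ in a projective embedding of $S$. Two such maps which agree at $2d+1$ points are equal. By \eqref{eq:wild}, almost all the maps $s\circ s_i$ coincide. Since the sections are generic, $s$ factors through $C$. So the monodromy of $\rho$ on the components of a general fibre of $Y\to C$ is solvable. It is finitely generated, and it is infinite because $\rho$ is large. Hence it has a subgroup of finite index which surjects onto $\ZZ$.

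It follows that each component of the geometric generic fibre has a connected finite \'etale cover with positive first Betti number. This cover is normal, so its semi-abelian Albanese variety is non-zero. It therefore has a non-constant morphism to an abelian variety or to $\GG_m$. After further replacements as above, we obtain a $C$-morphism $\alpha:Y\to\mathcal A$, non-constant on the generic fibre, where $\mathcal A$ is an abelian scheme over $C$ or $\GG_{m,C}$.

Fix $t_0\in C(k)$. The group $M$ of sections of $\mathcal A$ which are trivial at $t_0$ is finitely generated. For $\GG_m$ this is clear, and for an abelian scheme it follows from the Lang--N\'eron theorem. By N\'eron's specialization theorem (\cite[Chapter~9, \S6]{Lan}, \cite[\S11.1]{Ser}), there is a point $t_1\in C(k)$ at which evaluation is injective on $M$. Now \eqref{eq:wild}, at $t_0$ and $t_1$, shows that almost all the sections $\alpha\circ s_i$ coincide. Then $\alpha$ is constant on the generic fibre, a contradiction.
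\end{proof}

\begin{proof}[Proof of (2)]
Replace $X$ by a desingularization, namely the one in (F) if we assume (F). Choose $f_i\in\Sigma$ whose graphs form a generic sequence in $C\times X$. We work over $\CC$, and look for $t\in C(k)$ such that the points $f_i(t)$ form a generic sequence.

Consider diagrams $X\leftarrow X'\xrightarrow{s}S$ of dominant morphisms of integral varieties, with the following properties:
\begin{itemize}
\item $X'$ is smooth, quasi-projective and generically finite over $X$, and the $f_i$ lift to $X'$ after a fixed finite \'etale cover of $C$;
\item $s$ is constant along almost every lift;
\item the general fibre of $s$ is connected, and the monodromy group $N$ of $\rho$ on it is virtually solvable.
\end{itemize}
We continue to write $f_i:C\to X'$ for the lifts; their graphs are again generic. In such a diagram we can make any \'etale base change of $S$, and in particular we can shrink $S$, because the $s\circ f_i$ form a generic sequence of \emph{points}.

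\emph{Step 1: such a diagram exists.} Take $s:X'\to S$ as in (E), with its large representation $\sigma$ in $H$. The maps $s\circ f_i$ are bounded by Theorem~\ref{thm:bounded}. They therefore form a generic sequence of members of a family $P\times C\to S$, with $P$ smooth and connected. Since the graphs are generic, $P\times\{t\}\to S$ is dominant for general $t$. So $\sigma(\pi_1(P))$ is Zariski dense in $H$. It commutes with $\sigma(\pi_1(C))$, which is therefore trivial. As $\sigma$ is large, the maps in the family are constant.

We now choose a diagram with $\dim S$ maximal.

\emph{Step 2: $N$ is virtually nilpotent.} Suppose not. Then the identity component of the Zariski closure of $N$ is solvable but not nilpotent, so it surjects onto $\GG_a\rtimes\GG_m$. Hence a finite \'etale cover $Z$ of a very general fibre has a character $\chi$ of infinite order with $H^1(Z,\chi)\neq0$.

By \cite[Theorem~1]{ACM}, which refines \cite{Ara}, every component of the set of characters with non-zero $H^1$ is either a torsion point or the pull-back of such a component for an orbifold curve dominated by $Z$. The component through $\chi$ is of the second kind. Its orbifold curve is hyperbolic, since a virtually abelian group has no cohomology with values in a character of infinite order. So a finite \'etale cover of $Z$ dominates a hyperbolic curve.

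After an \'etale base change of $S$ and a finite \'etale cover of $X'$, we get a dominant $S$-morphism $X'\to\mathcal C$ to a family of hyperbolic curves. By the theorems of Riemann--Hurwitz and de Franchis, the non-constant maps from $C$ to the fibres of $\mathcal C\to S$ form a bounded family with finite fibres over $S$. Their graphs lie in a subset of $C\times\mathcal C$ of dimension at most $\dim S+1$, which is not dense. So $X'\to\mathcal C$ is constant along almost every $f_i$. Replacing $\mathcal C$ by its normalization in $X'$ gives a diagram with a base of larger dimension, a contradiction.

After a base change and a finite \'etale cover, we may assume that $N$ is torsion-free and nilpotent. We may also assume that $S$ is smooth, and that $s$ is a topological fibration with a section. Then $N$ is normal in the monodromy group $\Gamma'$ of $\rho$ on $X'$, and $\Gamma'$ has finite index in the monodromy group on $X$.

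\emph{Step 3: $\Gamma'$ acts through a finite group on every irreducible subquotient $\mathbb V$ of $N^{\mathrm{ab}}\otimes\QQ$.} If $\rho$ is semisimple, then the Zariski closure $G$ of $\Gamma'$ is reductive. A subgroup of finite index in the normal nilpotent subgroup $N$ is then central in $G^\circ$, and the assertion follows.

Now assume (F). We regard $\mathbb V$ as a local system on the finite \'etale cover $\widehat X\to X$ corresponding to $\rho^{-1}(\Gamma')$; the map $X'\to X$ factors through $\widehat X$. On $X'$, the local system $\mathbb V$ is a subquotient of the first homology of the fibres of $s$. After shrinking $S$, the latter is an extension of the first homology of an abelian scheme by a local system with finite monodromy.

Suppose that $\mathbb V$ has infinite monodromy. By Weil restriction, it then occurs in the first homology of an abelian scheme over a dense open subset $U\subset\widehat X$. The $\mathbb V$-isotypic part is a subvariation of Hodge structure \cite[\S4.2]{Del}. It therefore comes from an abelian scheme over $U$ whose homology local system extends to $\widehat X$. Using Zarhin's trick and a finite \'etale cover of $\widehat X$, we obtain a non-constant morphism $U\to\mathcal A_g^{[3]}$ with trivial local monodromy along $\widehat X\setminus U$. Since the Siegel space is a bounded domain and period maps with trivial local monodromy extend \cite[Theorem~9.5]{Gri}, this morphism extends to $\widehat X$. This contradicts (F).

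\emph{Step 4: conclusion.} The section of $s$ writes $\pi_1(X')$ as a semidirect product of the fundamental group of a fibre and $\pi_1(S)$. By Step 3, after a finite \'etale base change, $\pi_1(S)$ acts unipotently on $N^{\mathrm{ab}}\otimes\QQ$, and hence on the Malcev Lie algebra of $N$. Let $\Upsilon$ be its image in $\mathrm{Aut}(N)$. Then $N\rtimes\Upsilon$ embeds in a unipotent algebraic group. The homomorphism $\pi_1(X')\to N\rtimes\Upsilon$ thus gives a unipotent local system on $X'$, which has the same kernel as $\rho$ on the fundamental groups of the fibres of $s$.

Shrink $S$ so that it embeds in a torus $T'$, and let $h:X'\to\HH$ be the map of Lemma~\ref{lem:unipotent}. Then $\rho$ is trivial on every curve contracted by $(s,h):X'\to T'\times\HH$. Since $\rho$ is big, $(s,h)$ is generically finite. Apply Proposition~\ref{prop:torus} to the maps $(s,h)\circ f_i$, with $n=\dim X$. It gives $t\in C(k)$ such that the locus of the $f_i(t)$ has dimension $\dim X$. This completes the proof.
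\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rings}}

\begin{proof}[Proof of Theorem~\ref{thm:rings}]
Condition (2) of Theorem~\ref{thm:main} contains condition (1). Conversely, let $R''$ be as in (2), and embed $k$ over $R$ in $\overline{\Frac R''}$. Let $V$ be the spectrum of the $k$-algebra generated by $R''$. It is an integral variety over $k$, and $\Sigma=\XX(R'')$ is a set of morphisms $V\to X$. A point $t\in V(k)$ maps $R''$ onto a finitely generated $R$-subalgebra $R'\subset k$, and $\Sigma(t)\subset\XX(R')$.

If $\Sigma$ is infinite, then some $\XX(R')$ is infinite by Theorem~\ref{thm:spec}(1). Suppose that $\Sigma$ is dense. For each irreducible component $X_0$ of $X$, with its reduced structure, the elements of $\Sigma$ which map to $X_0$ have dense graphs in $V\times X_0$. Theorem~\ref{thm:spec}(2) gives a ring $R'$ whose points are dense in $X_0$. The ring generated by these finitely many rings has a dense set of points in $X$.
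\end{proof}

\begin{lemma}\label{lem:F}
Let $X$ be an integral variety over $k$, with a separated model $\XX$ of finite type over a finitely generated subring $R\subset k$. Let $R''\supset R$ be a finitely generated subring of an algebraically closed extension $k'$ of $k$. If $\XX(R'')$ is dense in $X_{k'}$, then $X$ satisfies {\rm(F)}.
\end{lemma}

\begin{proof}
Let $\widetilde X\to X$ be a desingularization, let $\widehat X\to\widetilde X$ be a connected finite \'etale cover, and let $\phi:\widehat X\to\mathcal A_g^{[3]}$ be a morphism. Enlarge $R$ so that these maps extend to models, the first being proper and the second finite \'etale. Enlarge $R''$ so that it contains $R$ and is smooth over $\ZZ$.

A dense set of points of $\XX(R'')$ lifts to $\widetilde X(\Frac R'')$, and the lifts are integral at all primes of height one. By purity, pulling back $\widehat X\to\widetilde X$ along a lift gives a finite \'etale cover of $\Spec R''$. There are only finitely many such covers of given degree \cite{HH}. So, after replacing $R''$ by a finite \'etale extension, we have a dense set of points of $\widehat X$ which are integral at all primes of height one.

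By Faltings's theorem over finitely generated fields \cite{Fal}, there are only finitely many principally polarized abelian varieties of dimension $g$ over $\Frac R''$ with good reduction at these primes. So $\phi$ takes finitely many values on a dense set, and is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The finiteness statement is part of Theorem~\ref{thm:rings}. For non-density, note that a large local system on $X$ pulls back to a big one on the normalization of each component. If $\XX(R'')$ is dense for some $R''$, then each component satisfies (F) by Lemma~\ref{lem:F}, so Theorem~\ref{thm:rings} applies again.
\end{proof}

\section{Dense orbits}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Put $K=k(X)$, and view the iterates $\varphi^n$ as points of $X(K)$. We first recall the standard reason why they are dense in $X_K$; compare \cite{AC,MS}. The closure $Z$ of $\{\varphi^n:n\ge n_0\}$ is independent of $n_0$ for large $n_0$. The field endomorphism $\varphi^*$ of $K$ sends $\varphi^n$ to $\varphi^{n+1}$, so it preserves $Z$. On an affine open subset of $X$, it therefore fixes the coefficients of the reduced echelon basis of the ideal of $Z$, taken with respect to a well-ordered $k$-basis of the coordinate ring. By hypothesis these coefficients lie in $k$. So $Z$ is defined over $k$. Since it contains the dominant map $\varphi^{n_0}$, it is all of $X_K$.

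Spread $X$ and $\varphi$ out to an integral model $\XX$ over a finitely generated subring of $k$, and let $\Spec R''$ be a dense affine open subset of $\XX$. The iterates give a dense subset of $\XX(R'')$. By Lemma~\ref{lem:F}, the variety $X$ satisfies (F). Now apply Theorem~\ref{thm:spec}(2) with $V=X$ and $\Sigma=\{\varphi^n:n\ge0\}$.
\end{proof}

\end{document}
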